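\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SF}{\mathbb{S}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Vector minimizers at infinity:\\ monotonicity and uniqueness of the junction in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $W:\R^m\to\R$ be a nonnegative potential with finitely many nondegenerate zeros, whose surface tensions satisfy the strict triangle inequalities. We show that every bounded entire minimizer of the vector Allen-Cahn equation in $\R^3$ converges at infinity to a unique polyhedral cone. No symmetry is assumed. In $\R^4$, on the contrary, there are minimizers with no polyhedral blow-down. The proof rests on an almost monotonicity formula for minimizers, valid in every dimension, and on a \L ojasiewicz inequality for partitions of $\R^3$. The latter also gives the uniqueness of tangent cones at every interior point of a minimizing configuration of immiscible fluids in $\R^3$.
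\end{abstract}

\section{Introduction}
We study the behavior at infinity of bounded solutions $u:\R^n\to\R^m$, $n\ge2$, of
\begin{equation}\label{eq}
\Delta u=W_u(u),
\end{equation}
where the zeros $a_1,\dots,a_N$ of $W\ge0$ represent $N\geq2$ phases. Set
\[J^\e_\Omega(u)=\int_\Omega\Big(\frac\e2|\nabla u|^2+\frac1\e W(u)\Big)dx,\qquad J=J^1.\]
A \emph{minimizer} is a map whose energy cannot be lowered by a compactly supported perturbation.

The model solutions are the junctions, which are close to a zero of $W$ in each sector of a conical partition of $\R^n$. They were first constructed under reflection symmetry \cite{bgs,gs,afs}. Fusco \cite{f} obtained planar $N$-junctions under rotation symmetry alone. A central point of his proof is to exclude that the interface keeps turning around the origin. Minimizing triple junctions without symmetry were found in \cite{ag,ss}, and Geng \cite{g} proved that their blow-down is unique. Planar four-junctions are constructed in \cite{afg}.

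We address the converse question: \emph{is every entire minimizer a junction?} There are two obstacles. The first is that Modica's inequality \cite{mo} fails for systems, so the monotonicity of
\[\Theta_u(x,r)=r^{1-n}J_{B_r(x)}(u)\]
is not available, and it is not clear that blow-downs are cones. Substitutes are known in the plane \cite{be,ss} and for special potentials \cite{lt}. The second obstacle is already present for sharp interfaces. For general surface tensions the minimizing cones of $\R^3$ are not classified. Many sheets may meet along an edge, and the edge may split under perturbation.

Our assumptions are the following.
\begin{description}
\item[H$_1$] $W\in C^2(\R^m)$ is nonnegative, $\{W=0\}=A=\{a_1,\dots,a_N\}$, each $W_{uu}(a_i)$ is positive definite, and $W_u(u)\cdot u\ge0$ for $|u|\ge M$.
\item[H$_2$] Let $d_W(p,q)$ be the infimum of $\int\sqrt{2W(\gamma)}\,|\dot\gamma|$ over the paths from $p$ to $q$. The surface tensions $\sigma_{ij}=d_W(a_i,a_j)$ satisfy $\sigma_{ij}<\sigma_{ik}+\sigma_{kj}$ for distinct $i,j,k$.
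\end{description}
We assume nothing about uniqueness or nondegeneracy of the connections. All minimizers are bounded and, after increasing $M$, satisfy $|u|\le M$.

For a partition $F=(F_1,\dots,F_N)$ of an open set $\Omega$ into sets of locally finite perimeter we put
\[u_F=\sum_ia_i\chi_{F_i},\qquad \mu_F=\sum_{i<j}\sigma_{ij}\,\Ha^{n-1}\llcorner(\partial^*F_i\cap\partial^*F_j),\qquad\Sigma_F=\operatorname{spt}\mu_F.\]
We write $|F\triangle G|$ for the measure of $\{u_F\ne u_G\}$. We call $F$ \emph{$\lambda$-minimizing} if
\[\mu_F(\Omega')\le\mu_G(\Omega')+\lambda|F\triangle G|\]
whenever $G=F$ outside a compact subset of an open set $\Omega'\Subset\Omega$, and \emph{minimizing} if $\lambda=0$. A \emph{cone} is a dilation invariant partition. It is \emph{polyhedral} if $\Sigma_F$ lies in finitely many hyperplanes. A \emph{blow-down} of $U$ is a partition $F$ such that $U(R_k\,\cdot)\to u_F$ in $L^1_{\rm loc}$ for some $R_k\to\infty$.

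\begin{theorem}\label{T1}
Assume $\mathbf H_1$ and $\mathbf H_2$, and let $U:\R^3\to\R^m$ be a minimizer. Then there are a polyhedral minimizing cone $F$ and positive constants $\beta,k,K,r_0$ such that
\begin{equation}\label{rate}
\int_{B_1}|U(Rx)-u_F(x)|\,dx\le K(\ln R)^{-\beta},\qquad R\ge2,
\end{equation}
and
\begin{equation}\label{exp}
|U(x)-a_i|\le Ke^{-k\dist(x,\partial Q_i)},\qquad x\in Q_i,
\end{equation}
where $Q_i=\{x\in F_i:|x|>r_0,\ \dist(x,\Sigma_F)>|x|(\ln|x|)^{-\beta/4}\}$. Moreover $\lim_{R\to\infty}\Theta_U(0,R)$ belongs to a finite set that depends only on the $\sigma_{ij}$.
\end{theorem}

The first obstacle can be removed in every dimension.

\begin{theorem}\label{T2}
Assume $\mathbf H_1$ and $\mathbf H_2$, and let $n\ge2$. There are $\alpha,C>0$ such that every minimizer $u$ of $J$ in $B_{10R}(x)$ satisfies
\begin{equation}\label{mono}
\Theta_u(x,r)\le\Theta_u(x,R)+Cr^{-\alpha},\qquad1\le r\le R.
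\end{equation}
Consequently all the blow-downs of an entire minimizer are minimizing cones, and they have the same density.
\end{theorem}

For two phases the blow-downs are flat up to dimension seven, by Simons' theorem. With more phases, Theorem \ref{T1} already fails in the next dimension.

\begin{theorem}\label{T3}
There are a smooth potential with six zeros that satisfies $\mathbf H_1$ and $\mathbf H_2$, and a minimizer $U:\R^4\to\R^m$, such that no blow-down of $U$ is polyhedral. Such a minimizer exists for every potential satisfying $\mathbf H_1$ whose tensions lie in a certain open set.
\end{theorem}

Our treatment of the second obstacle also works at small scales. Least energy configurations of immiscible fluids with prescribed volumes, with or without gravity, are $\lambda$-minimizing in small interior balls \cite{alm}, \cite[Ch.~29]{mag}.

\begin{theorem}\label{T4}
Let $\sigma_{ij}=\sigma_{ji}>0$ satisfy the strict triangle inequalities and let $F$ be $\lambda$-minimizing in $\Omega\subset\R^3$. Then $F$ has a unique tangent cone $G$ at each $x_0\in\Omega$. This cone is polyhedral, and for some $\beta,K>0$ and all small $r$,
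\[\int_{B_1}|u_F(x_0+rx)-u_G(x)|\,dx\le K|\ln r|^{-\beta}.\]
\end{theorem}

For equal tensions this is contained in Taylor's theorem \cite{t}, which uses the list of the minimizing cones. Regularity near cones that satisfy additional structural conditions is proved in \cite{d,ces}; see also the announcement \cite{w86}. For general tensions, regularity almost everywhere \cite{w96,leo} and the planar case \cite{mor} are known. To our knowledge uniqueness at every point of $\R^3$ was open.

Here is an outline. We first show that a minimizer of $J^\e$ is approximated, together with its energy, by an almost minimizing partition with an error $\e^\alpha$. This needs no information on the junctions, because compactness alone shows that the region where the interface is not flat at any scale above $s$ has energy $O(s^\beta)$. Since the error is summable over dyadic scales, Theorem \ref{T2} follows.

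In $\R^3$ we then prove that the density of an almost conical minimizing partition is very close to a fixed finite set. The trace on a sphere can be arbitrarily complicated. We replace it by the minimizer of a penalized problem, which turns out to be a network with a bounded number of edges. We straighten the edges and move the vertices by a finite dimensional gradient flow. Collapsing and colliding edges are handled by the uniformization theorem for semialgebraic sets. No classification or linearization of the cones is used.

The use of \L ojasiewicz inequalities for tangent cones is due to Simon \cite{si}. Building competitors from a gradient flow is an idea of \cite{esv}, and the straightening of arcs goes back to \cite{t,d}. The penalization is in the spirit of \cite{cl}.

Section \ref{basic} collects preliminary lemmas. Section \ref{LU} contains the energy bounds and the proof of Theorem \ref{T2}. Sections \ref{sphere} and \ref{loj} are devoted to the \L ojasiewicz inequality. Theorems \ref{T1} and \ref{T4} are proved in Section \ref{uniq}, and Theorem \ref{T3} in Section \ref{four}.

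\section{Basic lemmas}\label{basic}
We use the following standard facts \cite{ab,leo,mag}. The energy $\mu_F$ of an open set is lower semicontinuous under $L^1$ convergence. A $\lambda$-minimizing partition satisfies $\mu_F(B_r(x))\le Cr^{n-1}$ on interior balls with $\lambda r\le 5$. Sequences of $\lambda_k$-minimizing partitions with $\lambda_k\to\lambda$ subconverge, together with their measures, to $\lambda$-minimizing partitions. The weighted interface has generalized mean curvature bounded by $C\lambda$. Hence, if $F$ is $\lambda$-minimizing in $B_5$ and $\lambda\le1$, the ratio $\Theta_F(r)=r^{1-n}\mu_F(B_r)$ satisfies
\begin{equation}\label{mF}
\Theta_F(s)-\Theta_F(r)=\int_{B_s\setminus B_r}\frac{\nu_{\rm rad}^2}{|x|^{n-1}}\,d\mu_F+O(\lambda(s-r)),\qquad0<r<s<5,
\end{equation}
where $\nu_{\rm rad}$ is the radial component of the unit normal.

On $\bar B_M$ the potential is comparable to $\dist(\cdot,A)^2$. If $u$ minimizes $J^\e$ in $B_{r+\e}(x)$ and $r\ge\e$, then \cite{afs}
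\begin{equation}\label{apriori}
|\nabla u|\le C/\e\ \text{ in }B_r(x),\qquad J^\e_{B_r(x)}(u)\le Cr^{n-1}.
\end{equation}
As $\e\to0$, maps into $\bar B_M$ with bounded energy subconverge in $L^1$ to some $u_F$, and $\mu_F(\Omega)\le\liminf J^\e_\Omega$ on open sets. If the maps are minimizers, then $F$ is minimizing and the energy densities converge weakly to $\mu_F$. This is Baldo's theorem \cite{ba} together with the usual gluing argument. Finally, by $\mathbf H_2$, any two zeros $a_i,a_j$ are joined by a connection of energy $\sigma_{ij}$ \cite{zs}, which converges exponentially at both ends.

The first lemma is the elimination property of White and Leonardi \cite{w96,leo}. We include the proof because we also need it on the sphere.

\begin{lemma}\label{elim}
There is $\delta_0>0$ with the following property. Let $F$ be $\lambda$-minimizing in $B_r$, $\lambda r\le1$, and let $E=B_r\setminus(F_i\cup F_j)$, where $i=j$ is allowed. If $|E|\le\delta_0r^n$, then $|E\cap B_{r/2}|=0$.
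\end{lemma}
\begin{proof}
Let $i\ne j$ and set $\phi(k)=\frac12(\sigma_{ik}-\sigma_{jk}+\sigma_{ij})\in[0,\sigma_{ij}]$. By $\mathbf H_2$, $|\phi(k)-\phi(l)|\le\sigma_{kl}-c$ for $k\ne l$, $\{k,l\}\ne\{i,j\}$. For $\tau\in(0,\sigma_{ij})$, relabel the phase $k$ in $B_\rho$ as $i$ if $\phi(k)<\tau$ and as $j$ otherwise. On average over $\tau$, the interface between $k$ and $l$ then has tension $|\phi(k)-\phi(l)|$. If $i=j$, relabel all of $B_\rho$ as $i$. In both cases $V(\rho)=|E\cap B_\rho|$ satisfies
\[c\operatorname{Per}(E;B_\rho)\le CV'(\rho)+\lambda V(\rho)\quad\text{for a.e. }\rho.\]
For small $\delta_0$ the isoperimetric inequality gives $V^{(n-1)/n}\le CV'$, and this forces $V(r/2)=0$.
\end{proof}

With $i=j$, the lemma and the relative isoperimetric inequality give
\begin{equation}\label{low}
\mu_F(B_r(x))\ge cr^{n-1},\qquad x\in\Sigma_F.
\end{equation}

We say that $B_r(x)$ is \emph{flat} for a map $v$ if $\int_{B_r(x)}|v-v_0|^2<\delta_1r^n$, where $v_0$ equals $a_i$ and $a_j$ on the two sides of a hyperplane through $x$. Again $i=j$ is allowed. The \emph{core} of the ball is $B_{c_0r}(x)$. By Lemma \ref{elim} and the regularity theorem for almost minimal boundaries \cite[Ch.~26]{mag}, small $c_0\le\frac14$ and $\delta_1$ ensure the following.
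\begin{description}
\item[(R)] If $F$ is $\lambda$-minimizing in a flat ball $B_r(x)$ and $\lambda r\le1$, then at most two phases occur in $B_{2c_0r}(x)$. There $\Sigma_F$ is empty or is the graph of a function $f$ with $|\nabla f|\le1$ and $[\nabla f]_{C^{1/4}}\le r^{-1/4}$.
\end{description}
Set $\delta_A=\frac14\min_{i\ne j}|a_i-a_j|$.

\begin{lemma}\label{delim}
If $\delta_1$ is small, there is $K>0$ such that the following holds. Let $u$ minimize $J^\e$ in a flat ball $B_r(x)$ with phases $i,j$, and let $r\ge2K\e$. If $y\in B_{r/2}(x)$ and $|u(y)-a_l|<\delta_A$ for some $l\notin\{i,j\}$, then $\dist(u,A)\ge\delta_A$ at some point of $B_{K\e}(y)$.
\end{lemma}
\begin{proof}
Let $b(\rho)=\rho^{-n}\int_{B_\rho(y)}\dist(u,\{a_i,a_j\})^2$ and fix a small $\delta>0$. There is $K$ such that $b(\rho)\le\delta$ and $\rho\ge K\e$ imply $b(\rho/2)\le\delta$. Otherwise rescaled counterexamples converge to a minimizing partition that violates Lemma \ref{elim}. If $2^n\delta_1\le\delta$, we can iterate from $\rho=r/2$ and get $b(\rho)\le\delta$ for some $\rho<K\e$. Since $\delta$ is small, $|u-a_l|<\delta_A$ cannot hold throughout $B_\rho(y)$, and the claim follows by continuity.
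\end{proof}

From now on $\delta_1$ and $c_0$ are fixed.

\begin{lemma}\label{cover}
There are $\beta,C>0$ with the following property. Let $v$ minimize $J^\e$ in $B_2$, or let $\e=0$ and $v=u_F$ with $F$ $1$-minimizing in $B_2$. Let $0<s\le1$ and $s\ge\e$. Then $\bar B_1$ is covered by cores of flat balls of radius at least $s$, contained in $B_2$, together with balls whose radii $r_l\in[s,Cs]$ satisfy $\sum_lr_l^{n-1}\le Cs^\beta$.
\end{lemma}
\begin{proof}
1. There is $\rho\in(0,\frac14)$ such that, if $\e\le\rho$, then $\bar B_1$ is covered by cores of flat balls of radius at least $\rho$, and by balls centered in $\bar B_1$ with
\[\rho\le r_l\le\tfrac14,\qquad\sum_lr_l^{n-1}\le\tfrac12.\]
If not, take counterexamples $v_k$ with $\rho_k\to0$. They subconverge in $L^2(B_2)$ to some $u_G$. At $\Ha^{n-1}$-a.e. point, the blow-up of $G$ is a single phase or a pair of half spaces. So the points of $\bar B_1$ that lie in no core for $u_G$ form a compact $\Ha^{n-1}$-null set. This yields a finite cover of the required kind for $u_G$. Flatness is an open condition, so the same cover works for $v_k$ when $k$ is large, a contradiction.

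2. Define $\beta$ by $\rho^{-\beta}=2$, so that $\sum r_l^{n-1-\beta}\le1$. We may assume $s\le\rho$. After rescaling, apply Step 1 to each ball of the second kind whose radius is at least $s/\rho$, and repeat. The process ends with radii in $[s,s/\rho)$ that still satisfy $\sum r_l^{n-1-\beta}\le1$. This gives the estimate.
\end{proof}

\section{Lower and upper bounds for $J^\e$}\label{LU}
In this section $\e$ is small, $s=\e^{1/2}$, and $\alpha>0$ is a small exponent depending only on $n$, $W$ and $M$.

\begin{proposition}\label{lower}
If $u$ minimizes $J^\e$ in $B_{10}$, there is a partition $G$ of $B_8$ such that
\[\int_{B_8}|u-u_G|^2\le C\e^\alpha,\qquad\mu_G(B_r)\le J^\e_{B_{r+\e^\alpha}}(u)+C\e^\alpha\quad\text{for all }r\le8.\]
\end{proposition}
\begin{proof}
1. Let $I$ be the $K\e$-neighborhood of $\{\dist(u,A)\ge\delta_A\}$ and set $\omega=W(u)+\chi_I$. By \eqref{apriori} and a covering argument, $\int_{B_9}\omega\le C\e$. Hence there is a grid of cubes of side $s$ such that the integral of $\omega$ over the faces in $B_9$ is at most $C\e/s=Cs$.

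Consider the open cubes $Q$ that meet $B_8$. Call $Q$ good if $Q\subset B_{r/2}(x)$ for a flat ball $B_r(x)$ with $r\ge s$. Apply Lemma \ref{cover}, with a fixed multiple of $s$, in finitely many balls. Together with \eqref{apriori} it shows that the other cubes have total energy at most $Cs^\beta$. On a good cube Lemma \ref{delim} gives, for some $i\ne j$,
\begin{equation}\label{two}
\dist(u,\{a_i,a_j\})^2\le C\omega.
\end{equation}

2. On a good cube let $\phi=\min\{d_W(a_i,u),\sigma_{ij}\}$. For $\tau\in(0,\sigma_{ij})$ let $G^\tau$ have phase $i$ on $\{\phi<\tau\}$ and phase $j$ elsewhere. By the coarea formula, the mean over $\tau$ of $\mu_{G^\tau}(Q)$ is $\int_Q|\nabla\phi|\le J^\e_Q(u)$. The mean of $|u-u_{G^\tau}|^2$ is
\[\Big(1-\frac\phi{\sigma_{ij}}\Big)|u-a_i|^2+\frac\phi{\sigma_{ij}}|u-a_j|^2\le C\omega.\]
Here we used \eqref{two}, $\phi\le C|u-a_i|^2$ and $\sigma_{ij}-\phi\le C|u-a_j|^2$.

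On the other cubes take $\tau\in(\delta_A/2,\delta_A)$, give phase $k$ to $\{|u-a_k|<\tau\}$ for $k\ge2$, and phase $1$ to the rest. Then $|u-u_{G^\tau}|^2\le C\omega$, and the mean of $\mu_{G^\tau}(Q)$ is at most $CJ^\e_Q(u)$.

3. In each cube choose a generic $\tau$ for which
\[\mu_{G^\tau}(Q)+C_1\int_{\partial Q}|u-u_{G^\tau}|^2+\frac1s\int_Q|u-u_{G^\tau}|^2\]
does not exceed its mean, and let $G=G^\tau$ there. If $C_1$ is large, the boundary terms bound the energy of the interfaces on the faces. The sum over the cubes that meet $B_r$ is at most $J^\e_{B_{r+\sqrt ns}}(u)+Cs^\beta+Cs$. Both estimates follow.
\end{proof}

\begin{proposition}\label{upper}
Let $r\le8$ and let $G$ be any partition with $\mu_G(B_{r+\e^\alpha})\le C_0$. There is a Lipschitz map $v:B_r\to\bar B_M$ such that, with $C$ depending also on $C_0$,
\[\int_{B_r}|v-u_G|^2\le C\e^\alpha,\qquad J^\e_{B_r}(v)\le\mu_G(B_{r+\e^\alpha})+C\e^\alpha.\]
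\end{proposition}
\begin{proof}
1. Let $h=\e^\alpha$ and let $F$ minimize $\mu_F(B_{r+h})+h^{-1}|F\triangle G|$ among all partitions of $B_{r+h}$. Then $F$ is $h^{-1}$-minimizing, its energy is at most that of $G$, and $|F\triangle G|\le C_0h$. It suffices to approximate $F$.

Let $Z$ be the set of points of $\bar B_r$ that lie in no core of a flat ball of radius between $4s/c_0$ and $h$. Apply Lemma \ref{cover} in $Ch^{-n}$ balls of radius $h/2$. We find that $Z$ is covered by balls of radii $r_l$ comparable to $s$, with
\begin{equation}\label{bad}
\sum_lr_l^{n-1}\le Ch^{-1}(s/h)^\beta\le Ch^2,
\end{equation}
provided $\alpha$ is small.

2. Truncating the connections, we get uniformly Lipschitz paths $\gamma_{ij}:\R\to\bar B_M$ of energy at most $\sigma_{ij}+Ch$, equal to $a_i$ for $t\le-1/h$ and to $a_j$ for $t\ge1/h$, with $\gamma_{ji}(t)=\gamma_{ij}(-t)$. If $x\notin Z$, then (R) applies in $B_{4s}(x)$. If two phases $i,j$ occur there, set $v_1=\gamma_{ij}(d/\e)$ near $x$, where $d$ is the signed distance from $\Sigma_F$, positive in $F_j$. Otherwise set $v_1=u_F$. These local definitions agree.

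Let $v_0$ be the mollification of $u_F$ at scale $\e$, let $\chi=\min\{1,\dist(\cdot,Z)/s\}$, and put $v=\chi v_1+(1-\chi)v_0$. The energy density of $v$ is at most $C/\e$, and $v=u_F$ outside the $(\e/h)$-neighborhood $T$ of $\Sigma_F$. By \eqref{low}, $|T\cap B_r|\le C\e/h$, which gives the first estimate. By \eqref{low} and \eqref{bad}, $|T\cap\{\chi<1\}|\le C\e h$. So the set $\{\chi<1\}$ has energy at most $Ch$.

3. Fix $i,j$ and $|t|\le\e/h$. Let $S$ be the part of $\{d=t\}$ in $B_r\setminus Z$ that belongs to the pair $i,j$, and let $\Sigma_{ij}$ be their interface in $B_{r+h}$. Put $\ell=\e^{3/4}$. By (R), within distance $4\ell$ of a point of $S$ the interface is a graph with Lipschitz constant $C\e^{1/16}$. The same is then true of the level set $\{d=t\}$. Since $|t|/\ell\le\e^{1/16}$, for $x\in S$ and every $y$ we have
\[\Ha^{n-1}(\Sigma_{ij}\cap B_\ell(x))\ge(1-C\e^{1/16})b,\qquad\Ha^{n-1}(S\cap B_\ell(y))\le(1+C\e^{1/16})b,\]
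where $b$ is the area of an $(n-1)$-disk of radius $\ell$. Fubini's theorem on $\{(x,y)\in S\times\Sigma_{ij}:|x-y|<\ell\}$ gives $\Ha^{n-1}(S)\le(1+C\e^{1/16})\Ha^{n-1}(\Sigma_{ij})$. As $|\nabla d|=1$, the coarea formula bounds the energy of $v$ on $\{\chi=1\}$ by $\mu_F(B_{r+h})+Ch$.
\end{proof}

\begin{theorem}\label{approx}
There are $\alpha,C>0$ such that the following holds with $\lambda=\e^\alpha$. If $u$ minimizes $J^\e$ in $B_{10}$, there is a $\lambda$-minimizing partition $F$ of $B_5$ such that $\|u-u_F\|_{L^1(B_5)}\le C\lambda$ and, for $r\le4$,
\begin{equation}\label{sand}
J^\e_{B_r}(u)\le\mu_F(B_{r+\lambda})+C\lambda,\qquad\mu_F(B_r)\le J^\e_{B_{r+\lambda}}(u)+C\lambda.
\end{equation}
\end{theorem}
\begin{proof}
Let $\alpha$ be, for now, an exponent for which the two propositions hold.

1. Let $r\le7$ and $\e^{\alpha/2}\le h\le\frac14$. If $G'$ is a partition of $B_8$ with bounded energy and $\int_{B_{r+h}\setminus B_r}|u-u_{G'}|^2\le Ch^2$, then
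\begin{equation}\label{comp}
J^\e_{B_r}(u)\le\mu_{G'}(B_{r+2h})+Ch.
\end{equation}
Indeed, let $v$ be given by Proposition \ref{upper} on $B_{r+h}$. Interpolate linearly from $v$ to $u$ across a shell of thickness $\e$ contained in $B_{r+h}\setminus B_r$. On the shell, the energy density is at most $C$ times the sum of those of $u$ and $v$ and of $|u-v|^2/\e$. Among $[h/\e]$ disjoint shells one has energy at most $C(\e+h^2)/h\le Ch$. Now \eqref{comp} follows from the minimality of $u$.

2. Let $G$ be as in Proposition \ref{lower} and let $h=\e^{\alpha/2}$. Choose $r_*\in(6,7)$ such that $u$ has energy at most $Ch$ in $B_{r_*+3h}\setminus B_{r_*}$. Let $F$ minimize $\mu_F(B_{r_*+2h})+h^{1/2}|F\triangle G|$ subject to $F=G$ outside $B_{r_*}$. Then $F$ is $h^{1/2}$-minimizing in $B_6$. By Proposition \ref{lower} and \eqref{comp},
\[h^{1/2}|F\triangle G|\le\mu_G(B_{r_*+2h})-\mu_F(B_{r_*+2h})\le Ch.\]

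3. Put $h'=h^{1/4}$. Then $|F\triangle G|+\int_{B_8}|u-u_F|^2\le Ch'^2$, and \eqref{comp} gives $J^\e_{B_r}(u)\le\mu_F(B_{r+2h'})+Ch'$. Conversely, replace $F$ by $G$ inside a sphere of radius in $(r,r+h')$ on which they differ on a set of area at most $Ch'$. This gives
\[\mu_F(B_r)\le\mu_G(B_{r+h'})+Ch'\le J^\e_{B_{r+2h'}}(u)+Ch'.\]
The theorem follows with $\alpha/9$ in place of $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Apply Theorem \ref{approx} to $u(x+R\,\cdot)$ with $\e=1/R$. If $\frac12\le r/R\le1-2\lambda$, then \eqref{sand} and \eqref{mF} give
\[\Theta_u(x,r)\le\Theta_F(r/R+\lambda)+C\lambda\le\Theta_F(1-\lambda)+C\lambda\le\Theta_u(x,R)+CR^{-\alpha}.\]
The resulting inequality follows from \eqref{apriori} if $1-2\lambda\le r/R\le1$ or if $R$ is bounded. Summing over dyadic scales we obtain \eqref{mono}. For an entire minimizer, $\Theta_u(0,R)$ therefore has a limit. Every blow-down $F$ has $\Theta_F$ identically equal to this limit, and is a cone by \eqref{mF}.
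\end{proof}

\section{Almost minimizing partitions of the sphere}\label{sphere}
For a partition $\Gamma$ of $\SF^2$ let $L(\Gamma)=\mu_\Gamma(\SF^2)$ be its weighted length. We call $\Gamma$ $\Lambda$-minimizing if $L(\Gamma)\le L(G)+\Lambda|\Gamma\triangle G|$ for all $G$. The local structure is as in the planar theory \cite{mor}. What we need are bounds that are uniform in $\Gamma$.

\begin{proposition}\label{net}
There is $K$, depending only on $\Lambda$ and the $\sigma_{ij}$, such that the interface $\Sigma$ of every $\Lambda$-minimizing partition of $\SF^2$ has the following properties.
\begin{enumerate}
\item[(i)] It is an embedded graph of length at most $K$, with at most $K$ edges. Each edge separates two phases and is a $C^{1,1}$ curve of curvature at most $K$.
\item[(ii)] Any $x,y\in\Sigma$ with $|x-y|\le1/K$ are joined in $\Sigma$ by a path of length at most $K|x-y|$.
\end{enumerate}
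\end{proposition}
\begin{proof}
Comparison with a single phase gives $L(\Gamma)\le4\pi\Lambda$. Lemma \ref{elim}, (R) and compactness hold in small discs $D_r(p)=\SF^2\cap B_r(p)$, with the same proofs. Rescalings with $r\to0$ subconverge to minimizing partitions of the plane. The weighted curve $\Sigma$ has bounded generalized curvature in $\R^3$. So $\theta(p,r)=\mu_\Gamma(D_r(p))/r+Cr$ is bounded and nondecreasing for $r\le1$.

1. Let $Z$ be the set of points all of whose neighborhoods meet at least three phases in positive measure. There is $c>0$ such that
\begin{equation}\label{drop}
p,p'\in Z,\quad0<r=|p-p'|\le c\quad\Longrightarrow\quad\theta(p,2r)-\theta(p,r/2)\ge c.
\end{equation}
Otherwise rescaled counterexamples converge to a planar minimizer which, by \eqref{mF}, consists of finitely many sectors in $\{\frac12<|x|<2\}$. At most two phases occur near the limit of $p'$, and Lemma \ref{elim} contradicts $p'\in Z$.

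2. By \eqref{drop}, the distances from a point of $Z$ to the other points of $Z$ fall in at most $K_0$ intervals $[2^j,2^{j+1})$. A finite set with this property has at most $C^{K_0}$ points. Indeed, if its diameter is $D>0$, each point has another at distance at least $D/2$. Cut the set into $C$ pieces of diameter less than $D/4$. Each piece has the property with $K_0-1$, and we conclude by induction. (For this way of counting compare \cite{cn}.) Thus $\#Z$ is bounded.

Outside $Z$ we have locally an almost minimal boundary in dimension two, hence a $C^1$ curve. Its curvature is bounded by the first variation. Closed components of $\Sigma\setminus Z$ therefore have length bounded below, and their number is bounded. The other components are arcs with ends in $Z$. The bound on $\theta(p,0^+)$ controls the number of ends at $p$. This proves (i).

3. If $x,y$ are in the same component of $\Sigma\cap\bar D_r(x)$, they are joined by a path of length at most $Cr$. So, if (ii) fails, there are $\Sigma_k$ and points $x_k,y_k$ in different components of $\Sigma_k\cap\bar D_{R_k}(x_k)$, with $R_k\to0$ and $|x_k-y_k|/R_k\to0$. Since $\theta$ is monotone and bounded, we can choose $|x_k-y_k|\ll r_k\ll R_k$ such that the rescalings by $r_k$ about $x_k$ converge to a planar cone. By (R), in the rescaled annulus $\{\frac12<|x|<3\}$ the set $\Sigma_k$ consists of one arc for each ray of the cone, and these arcs converge in $C^1$.

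Let $\Sigma_k'$ and $\Sigma_k''$ be the components of $x_k$ and $y_k$ in the rescaled closed disc of radius $2$. By (i) they are relatively open and closed. Hence each of them separately satisfies
\[\Big|\int\operatorname{div}_\Sigma X\,d\mu\Big|\le Cr_k\int|X|\,d\mu\]
for fields $X$ supported in $B_2$. Let $\varphi$ be a cutoff equal to $1$ on $B_1$. The choice $X=\varphi x$ shows that each component contains at least one of the arcs. Along a subsequence we thus get two fixed, disjoint, nonempty sets of rays. The choice $X=\varphi e$, with $e$ constant, shows that in each set the sum of the unit directions, weighted with the tensions, is zero.

On the other hand, the ends of two disjoint connected graphs in a disc do not alternate on its boundary. So the two sets of rays lie in disjoint arcs of the circle. One of these arcs is shorter than $\pi$, and the corresponding sum is not zero. This contradiction proves (ii).
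\end{proof}

\section{A \L ojasiewicz inequality for the density}\label{loj}
\begin{theorem}\label{L}
There are a finite set $\V\subset\R$ and constants $\kappa\in(0,1)$, $C>0$, depending only on the $\sigma_{ij}$, with the following property. If $F$ is $\lambda$-minimizing in $B_5\subset\R^3$ and $\lambda\le1$, then
\[\dist(\Theta_F(1),\V)\le C\eta^{1+\kappa},\qquad\text{where }\ \eta^2=\lambda+\int_{B_2\setminus B_1}\nu_{\rm rad}^2\,d\mu_F.\]
Moreover every minimizing cone in $\R^3$ is polyhedral.
\end{theorem}

\subsection{Moving networks}
If edges cross, a network need not bound a partition. We must therefore specify which deformations are allowed.

Let $\mathcal G$ be a finite oriented graph. Each edge $e\simeq[0,1]$ carries a left phase $k(e)$, a right phase $l(e)$ and the weight $\sigma_e=\sigma_{k(e)l(e)}$. We assume that each chain $c_i=\sum_{k(e)=i}e-\sum_{l(e)=i}e$ is a cycle. Fix an open cap $D\subset\SF^2$ with center $q$, and a phase $i_0$.

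Let $H:\mathcal G\to\SF^2\setminus D$ be Lipschitz. For $y\notin H(\mathcal G)$, let $w_i(y)$ be $\delta_{ii_0}$ plus the winding number of $H(c_i)$ about $y$ in the plane $\SF^2\setminus\{q\}$. We call $H$ \emph{admissible} if the $w_i$ are the characteristic functions of a partition. Set $L(H)=\sum_e\sigma_e\int_e|\partial_sH|\,ds$. The \emph{action} of a Lipschitz homotopy $H_\tau$, $0\le\tau\le1$, is
\[\mathcal K=\int_0^1\sum_e\sigma_e\int_e|\partial_\tau H|^2|\partial_sH|\,ds\,d\tau.\]

\begin{lemma}\label{sweep}
Let all the $H_\tau$ be admissible, let $1\le r_1<r_2\le2$, and put $\tau(r)=\frac{r-r_1}{r_2-r_1}$. Let $G$ be the partition of $\{r_1<|x|<r_2\}$ whose rescaled slice at radius $r$ is induced by $H_{\tau(r)}$. Then its energy is at most
\[\int_{r_1}^{r_2}rL(H_{\tau(r)})\,dr+\frac{4\mathcal K}{r_2-r_1}.\]
\end{lemma}
\begin{proof}
Let $h(r,s)=rH_{\tau(r)}(s)$. Up to orientation, the boundary of $G_i$ in the shell is the current $h_\#([r_1,r_2]\times c_i)$. At almost every point of the interface between $G_i$ and $G_j$, the oriented pairs of phases carried by its preimages thus form a unit flow from $i$ to $j$. This flow contains a path from $i$ to $j$, so the weights of the preimages add up to at least $\sigma_{ij}$. Hence the energy is at most the weighted area of $h$. The area element is at most
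\[r|\partial_sH|\sqrt{1+r^2|\partial_rH|^2}\le|\partial_sH|\,(r+4|\partial_rH|^2),\]
and we integrate.
\end{proof}

\begin{lemma}\label{descent}
Given $\Lambda,\zeta>0$, there are a finite set $\V'$ and constants $\kappa\in(0,1)$, $C$ with the following property. For each $\Lambda$-minimizing partition $\Gamma$ of $\SF^2$ there is a homotopy of admissible maps such that $H_0$ induces $\Gamma$, $L(H_0)=L(\Gamma)$, $L(H_\tau)$ is nonincreasing, and $d=L(H_0)-L(H_1)$ satisfies
\[\mathcal K\le\zeta d,\qquad\dist(L(\Gamma),\V')\le Cd^{(1+\kappa)/2}.\]
If $d=0$, the interface of $\Gamma$ consists of finitely many geodesic arcs.
\end{lemma}
\begin{proof}
We put $0$ in $\V'$ and assume that the interface $\Sigma$ is not empty. By Proposition \ref{net}(i) there is a point $q$ with $\dist(q,\Sigma)\ge2c_1$, where $c_1>0$ is uniform. After a rotation $q$ is the north pole. Let $D=D_{c_1}(q)$ and let $i_0$ be the phase at $q$.

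1. \emph{Straightening.} Subdivide $\Sigma$ into at most $K'$ arcs of length at most $\ell_0$, where $\ell_0$ is small and $K'$ depends only on $K$ and $\ell_0$. Let $\mathcal G$ be the resulting labelled graph. For each arc use longitude and latitude relative to the great circle through its ends. By the curvature bound, the arc is the graph of a function $f$ on $[0,\ell]$, $\ell\le\ell_0$, which vanishes at the ends and satisfies $|f'|\le C\ell_0$. Let $H_\tau$ parametrize the graph of $(1-\tau)f$ proportionally to longitude.

The graph of $tf$ has length $\mathcal L(t)=\int_0^\ell(\cos^2(tf)+t^2f'^2)^{1/2}$. For small $\ell_0$, Poincar\'e's inequality gives
\[\mathcal L'(t)\ge t\int_0^\ell\Big(\frac12f'^2-2f^2\Big)\ge\frac t4\int_0^\ell f'^2.\]
So the length is nonincreasing in $\tau$ and drops by at least $\frac18\int f'^2$. The arc contributes at most $2\sigma_e\int f^2\le2\sigma_e\ell_0^2\int f'^2$ to the action. If $d_1$ is the total drop of $L$, the action is therefore at most $16\ell_0^2d_1\le\zeta d_1/2$. If $d_1=0$, all the arcs are geodesic.

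We check admissibility. Regard $H_\tau$ as a map on $\Sigma$. The displacement $X=H_\tau-\mathrm{id}$ and its derivative along $\Sigma$ are $O(\ell_0)$. By Proposition \ref{net}(ii), $X$ has Lipschitz constant $O(\ell_0)$ for the Euclidean distance. Extend it to $\SF^2$ with bounds of the same order. For small $\ell_0$, the map $x\mapsto(x+X)/|x+X|$ is a bi-Lipschitz homeomorphism of $\SF^2$, close to the identity, that extends $H_\tau$. The image of $\Gamma$ is the partition induced by $H_\tau$. We now fix $\ell_0$.

2. \emph{The space of geodesic networks.} Only finitely many pairs $(\mathcal G,i_0)$ can occur. Fix one. A map $p$ from the vertices to $\SF^2$, whose chords $\ell_e=|p(e(1))-p(e(0))|$ are at most $1$, determines a map $H^p$ that is a constant speed shortest geodesic on each edge. Let $S$ be the set of the pairs $(p,(\ell_e))$ such that $H^p$ avoids $D$ and is admissible. Edges are allowed to overlap or to have length zero.

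The set $S$ is compact and semialgebraic. Indeed, the $w_i$ are locally constant on the semialgebraic set of the pairs $(p,y)$ such that $H^p$ avoids $D$ and $y$. This set has finitely many components, each semialgebraic. The non-admissible $p$ are the projection of a union of components, and so form a relatively open semialgebraic set.

By the uniformization theorem \cite[Theorem 0.1]{bm}, a compact semialgebraic set is the image of a compact real analytic manifold under an analytic map. Let $\pi:\mathcal M\to S$ be such a map, and fix a Riemannian metric on $\mathcal M$. The weighted length
\[g=\sum_e2\sigma_e\arcsin\Big(\frac{\ell_e\circ\pi}2\Big)\]
is analytic on $\mathcal M$. It has finitely many critical values, and we put them in $\V'$. The gradient inequality of \L ojasiewicz \cite{lo} and compactness give, for some $\kappa\in(0,1)$,
\begin{equation}\label{grad}
\dist(g,\V')\le C|\nabla g|^{1+\kappa}\quad\text{on }\mathcal M.
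\end{equation}

3. \emph{Moving the vertices.} Lift the final network of Step 1 to a point $z(0)\in\mathcal M$, and solve $z'=-s_0\nabla g(z)$ on $[0,1]$. The path $\pi(z(\tau))$ gives a homotopy of admissible maps with $|\partial_\tau H|\le C|z'|$. The length decreases by $d_2=s_0\int_0^1|\nabla g(z)|^2d\tau$. The action is at most $Cs_0d_2\le\zeta d_2/2$, if $s_0$ is a small constant. At some time $|\nabla g|^2\le d_2/s_0$, and \eqref{grad} yields
\[\dist(L(\Gamma),\V')\le d_1+d_2+Cd_2^{(1+\kappa)/2}.\]
Run the two homotopies one after the other at double speed. Since $d=d_1+d_2$ is bounded, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{L}}
1. Let $\Theta=\Theta_F(1)$ and let $\Gamma_r$ be the slice of $F$ on $\partial B_r$, rescaled to $\SF^2$. By the coarea formula, $rL(\Gamma_r)\,dr$ is the image of $(1-\nu_{\rm rad}^2)^{1/2}\mu_F$ under $x\mapsto|x|$. On $(1,2)$ it therefore differs from $d(r^2\Theta_F(r))$ by a measure of mass at most $\eta^2$. By \eqref{mF}, the total variation of $\Theta_F$ on $[1,2]$ is at most $C\eta^2$. Hence
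\begin{equation}\label{slices}
\int_1^2|L(\Gamma_r)-2\Theta|\,dr\le C\eta^2.
\end{equation}
Choose $r_1\in(1,\frac54)$ such that $\Gamma=\Gamma_{r_1}$ is the trace of $F$ from both sides and $|L(\Gamma)-2\Theta|\le C\eta^2$.

2. We make room for a competitor. Compress the part of $F$ in $\{r_1<|x|<2\}$ into $\{\frac32<|x|<2\}$ by an affine change of the radius. If $a$ and $b$ are the tangential and radial stretching factors, the area element is multiplied by
\[\big(a^2b^2(1-\nu_{\rm rad}^2)+a^4\nu_{\rm rad}^2\big)^{1/2}\le ab(1-\nu_{\rm rad}^2)^{1/2}+C\nu_{\rm rad}^2.\]
By the coarea formula and \eqref{slices}, the compressed part has energy at most $\int_{3/2}^22\Theta r\,dr+C\eta^2$. The original part has energy at least $\int_{r_1}^22\Theta r\,dr-C\eta^2$.

The empty shell $\{r_1<|x|<\frac32\}$ now faces the slice $\Gamma$ on both sides. Fill it with any partition, and let $\mathcal E$ be the resulting energy in the closed shell. Since $F$ is $\lambda$-minimizing,
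\begin{equation}\label{room}
\mathcal E\ge\int_{r_1}^{3/2}rL(\Gamma)\,dr-C\eta^2.
\end{equation}

3. Let $\bar\sigma=\max\sigma_{ij}$, $\Lambda=192\bar\sigma$ and $\zeta=1/2304$. Let $\Gamma'$ minimize $L(G)+\Lambda|G\triangle\Gamma|$ among the partitions of $\SF^2$. Then $\Gamma'$ is $\Lambda$-minimizing and
\[d_0:=L(\Gamma)-L(\Gamma')\ge\Lambda|\Gamma\triangle\Gamma'|.\]
Apply Lemma \ref{descent} to $\Gamma'$. Divide $(r_1,\frac32)$ into three equal intervals, each of length at least $\frac1{12}$. Run $H_\tau$ forward in the first, keep $H_1$ in the second, and run $H_\tau$ backward in the third. The two jumps between $\Gamma$ and $\Gamma'$ cost at most $8\bar\sigma|\Gamma\triangle\Gamma'|\le d_0/24$. By Lemma \ref{sweep},
\[\mathcal E\le\int_{r_1}^{3/2}rL(\Gamma)\,dr-\frac{d_0+d}{12}+\frac{d_0}{24}+96\zeta d=\int_{r_1}^{3/2}rL(\Gamma)\,dr-\frac{d_0+d}{24}.\]
With \eqref{room} this gives $d_0+d\le C\eta^2$. Therefore
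\[\dist(2\Theta,\V')\le C\eta^2+d_0+Cd^{(1+\kappa)/2}\le C\eta^{1+\kappa},\]
and we take $\V=\frac12\V'$. If $F$ is a minimizing cone, then $\eta=0$ and $d_0=d=0$. So $\Gamma=\Gamma'$ is bounded by finitely many geodesic arcs.\qed

\section{Uniqueness of the limit cone}\label{uniq}
We prove Theorems \ref{T1} and \ref{T4} together. Throughout, $k$ is a large integer.

1. For Theorem \ref{T1} let $v_k=U(2^k\cdot)$ and $\Theta_k=\Theta_U(0,2^k)$, and let $F^k$ be the partition associated to $v_k$ by Theorem \ref{approx}. For Theorem \ref{T4} let $F^k=2^k(F-x_0)$, $v_k=u_{F^k}$, $\Theta_k=\Theta_{F^k}(1)$ and $\alpha=1$. In both cases $F^k$ is $\lambda_k$-minimizing in $B_5$ with $\lambda_k\le C2^{-\alpha k}$. By \eqref{mono} or \eqref{mF}, $\Theta_k$ has a limit $\Theta_*$. Set
\[e_k=\pm(\Theta_*-\Theta_k)+C_12^{-\alpha k},\qquad\eta_k^2=e_{k-3}-e_{k+3},\]
with the plus sign in the first case and the minus sign in the second. If $C_1$ is large, then $e_k-e_{k+1}\ge2^{-\alpha k}$, and $e_k\downarrow0$.

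For $1\le r\le4$, the number $\Theta_{F^k}(r)$ lies between $\Theta_{k-3}$ and $\Theta_{k+3}$, up to an error $C2^{-\alpha k}$. This follows from \eqref{sand} and \eqref{mono}, or from \eqref{mF}. Consequently
\begin{equation}\label{etak}
\lambda_k+\int_{B_4\setminus B_1}\nu_{\rm rad}^2\,d\mu_{F^k}\le C\eta_k^2,\qquad e_{k-3}\le|\Theta_{F^k}(1)-\Theta_*|+C\eta_k^2.
\end{equation}

2. Since $\eta_k\to0$, Theorem \ref{L} shows that $\Theta_*\in\V$. As $\V$ is finite, $\Theta_*$ is eventually the point of $\V$ closest to $\Theta_{F^k}(1)$. Hence $e_{k-3}\le C\eta_k^{1+\kappa}$. With $\gamma=1/(1+\kappa)\in(\frac12,1)$ we obtain
\[e_{k-3}-e_{k+3}\ge c\,e_{k-3}^{2\gamma},\qquad\eta_k\le C\,\frac{e_{k-3}-e_{k+3}}{e_{k-3}^\gamma}\le C\big(e_{k-3}^{1-\gamma}-e_{k+3}^{1-\gamma}\big).\]
The first inequality gives $e_k\le Ck^{-1/(2\gamma-1)}$. The second then gives, for some $\beta>0$,
\begin{equation}\label{sum}
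\sum_{j\ge k}\eta_j\le Ck^{-\beta}.
\end{equation}

3. The radial derivative of $u_{F^k}$ is a measure bounded by $C|\nu_{\rm rad}|\mu_{F^k}$. By the Cauchy--Schwarz inequality, \eqref{etak} and $\|v_k-u_{F^k}\|_{L^1(B_5)}\le C\lambda_k$,
\[\int_{B_2\setminus B_1}|v_k(tx)-v_k(x)|\,dx\le C\eta_k,\qquad1\le t\le2.\]
By \eqref{sum} the whole family of rescalings converges in $L^1(B_2\setminus B_1)$ at the rate $k^{-\beta}$. Summing over dyadic shells gives the same rate in $B_1$. The limit is a minimizing cone, and it is polyhedral by Theorem \ref{L}. This proves Theorem \ref{T4} and \eqref{rate}.

4. It remains to prove \eqref{exp}. We use the density estimate for vector minimizers \cite{af}, \cite[Ch.~5]{afs}: for small $\delta>0$, if $|U(x)-a_i|\ge\delta$, then
\[|B_r(x)\cap\{|U-a_i|>\delta/2\}|\ge cr^3,\qquad r\ge1.\]
For $x\in Q_i$ and $r=|x|(\ln|x|)^{-\beta/4}$ this contradicts \eqref{rate} with $R=2|x|$, provided $r_0$ is large. So $|U-a_i|<\delta$ in $Q_i$. By $\mathbf H_1$ we then have $\Delta|U-a_i|^2\ge c|U-a_i|^2$ in $Q_i$, and comparison on balls gives \eqref{exp}.\qed

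\section{A curved junction in $\R^4$}\label{four}
The idea is to split one cell of the simplicial cone into two phases that have a very cheap interface and prefer different walls. For small $t>0$, consider six phases whose tensions differ by less than $t^2$ from
\begin{equation}\label{tens}
\begin{split}
&\sigma_{ij}=1\ \ (1\le i<j\le4),\qquad\sigma_{56}=t,\\
&\sigma_{15}=\sigma_{25}=\sigma_{36}=\sigma_{46}=1,\qquad\sigma_{35}=\sigma_{45}=\sigma_{16}=\sigma_{26}=1+\tfrac9{10}t.
\end{split}
\end{equation}
They satisfy $\mathbf H_2$. To realize them, place the zeros at the vertices of a simplex in $\R^5$. Take a smooth $W_0$ satisfying $\mathbf H_1$ such that the integrals of $\sqrt{2W_0}$ on the edges are the numbers \eqref{tens}. Let $\Psi\ge0$ be smooth, constant near infinity, and zero exactly on the edges. As $k\to\infty$, paths of bounded length for $W_0+k\Psi$ are confined to shrinking neighborhoods of the edges. So the tensions converge to the distances in the weighted graph, which are \eqref{tens}.

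Let $v_1,\dots,v_5$ be the vertices of a regular simplex $T\subset\R^4$ with unit edges, centered at $0$. Let $S$ be the cone with cells $\{x:v_i\cdot x=\max_jv_j\cdot x\}$ and unit tensions, and let $\Theta_S$ be its density. For a partition $F$ with six phases, let $\hat F$ be obtained by merging the phases $5$ and $6$. Let $\mathsf g$ be the standard Gaussian measure. We measure the distance between partitions by the $L^1(\mathsf g)$ distance of their characteristic functions. A \emph{copy} of $S$ is its image under an orthogonal map.

\begin{lemma}\label{nopoly}
There is $\delta_2>0$ such that, for small $t$, no polyhedral minimizing cone $F$ has $\hat F$ within distance $\delta_2$ of a copy of $S$.
\end{lemma}
\begin{proof}
1. We use the classical reciprocal figure. Around each face of codimension two of a polyhedral minimizing cone, the normals weighted with the tensions add up to zero. The complement of the faces of codimension three is simply connected. So there is a map $\xi$, constant on each cell, which jumps by $\sigma_{ij}\nu$ when an interface is crossed in the direction of its normal $\nu$. The function $h(x)=\xi(x)\cdot x$ is convex and $\Delta h=\mu_F$. It is the support function of a polytope $\Pi$ whose normal fan is $F$. The vertices of $\Pi$ are labelled by phases, and its edges have the corresponding lengths $\sigma_{ij}$. By blow-up, the normal fan of each $2$-face is a planar minimizing cone.

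2. Suppose that the lemma fails along $t\to0$, with $\hat F\to S$. Lower semicontinuity and comparison with $S$ give $\mu_F\to\mu_S$. A one-homogeneous harmonic function is linear. Hence, after translations, $\Pi\to T$ and $\nabla h$ converges almost everywhere. Thus $\Pi$ has a vertex $\xi_i\to v_i$ labelled $i$ for each $i\le4$, and a vertex near $v_5$ labelled $5$ or $6$. Call a vertex \emph{light} if its label is $5$ or $6$, and \emph{heavy} otherwise.

Every edge at a heavy vertex has length $1+o(1)$, so both of its ends are near vertices of $T$. The vertices of a polytope that lie in an open half space span a connected subgraph. So a small cap of $\Pi$ at $v_i$ that contains a heavy vertex contains no other vertex. It follows that $\xi_1,\dots,\xi_4$ are the only heavy vertices.

3. Two edges joining a light vertex to other light vertices cannot lie in the same $2$-face. Otherwise a planar minimizing cone would have a sector of angle less than $\pi$ with the same phase on both sides, and we could cut the corner. Since $\Pi$ is four-dimensional, each edge lies in at least three $2$-faces. Hence every light vertex is adjacent to at least three of the $\xi_i$, and it lies near $v_5$.

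If there are two or more light vertices, two of them are joined by an edge, with unit direction $e$. They have two common neighbors $\xi_i,\xi_j$. Put $n_i=v_5-v_i$. By \eqref{tens}, both $|e\cdot n_i|$ and $|e\cdot n_j|$ tend to $\frac9{10}$. This is impossible, because $n_i\cdot n_j=\frac12$ implies $|e\cdot n_i|+|e\cdot n_j|\le\sqrt3<\frac95$.

If there is only one light vertex, say with label $5$, then $\Pi$ is a simplex and has a $2$-face labelled $3,4,5$. In the corresponding planar cone, insert at the tip of sector $5$ a triangle of phase $6$ with two unit sides along the rays. The energy changes by $(\sqrt3-\frac95+o(1))t<0$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
As in \cite{afg}, we follow the junction through smaller and smaller scales. Let $P$ be a continuous map from $\R^m$ to the simplex of probability vectors of $\R^5$, with $P(a_i)=e_i$ for $i\le5$ and $P(a_6)=e_5$. Given $u$, put $u_{z,r}=P(u(z+r\,\cdot))$. We call $(z,r)$ \emph{$\delta$-good} if $u_{z,r}$ is within $\delta$ of a copy of $S$ in $L^1(\mathsf g)$, and \emph{balanced} if all the components of $\int u_{z,r}\,d\mathsf g$ equal $\frac15$. Fix a small $\delta>0$.

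1. There is $\tau\in(0,1)$ such that, for small $t$ and $r\ge r_*(W)$, a balanced pair $(z,r)$ is $\delta$-good provided
\begin{equation}\label{hyp}
\Theta_u(z,\rho)\le\Theta_S+\tau,\qquad\tau r\le\rho\le r/\tau.
\end{equation}
If not, let first $r\to\infty$ and then $\tau,t\to0$. We get a partition into five sets of Gaussian measure $\frac15$ which is not a copy of $S$, and whose interface has area at most $\Theta_S\rho^3$ in each $B_\rho$. Its Gaussian perimeter is then at most that of $S$. This contradicts the theorem of Milman and Neeman \cite{mn}, by which the copies of $S$ are the only minimizers of Gaussian perimeter among the partitions of $\R^4$ into five sets of equal measure.

2. If $(z,r)$ is $\delta$-good, there is a balanced pair $(z',r/2)$ with $|z'-z|\le C\delta r$. Indeed, on $B_1$ the map $y\mapsto\int u_{z+ry,r/2}\,d\mathsf g$ is within $C\delta$ of the corresponding map for a copy of $S$. For $S$ itself, the latter map has differential $y\mapsto c\,(v_i\cdot y)_i$ at $0$, with $c>0$. It is thus a local diffeomorphism into the simplex, and Brouwer's theorem applies.

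3. Let $\e=1/R$. Approximate $S$ in $B_2$ by Proposition \ref{upper}, with phase $5$ in the fifth cell. Replace this map in $B_1$ by a minimizer with the same boundary values, and extend it by $u_S$ outside $B_2$. Let $u$ be the result dilated by $R$, so that $u$ minimizes $J$ in $B_R$.

Let $R\to\infty$ and then $t\to0$. Any limit of the merged partitions equals $S$ outside $B_1$ and has no more area than $S$. It must be $S$. In fact the constant vectors $v_i$ calibrate $S$ \cite{lm}, so the interfaces of the limit $G$ have the normals $v_i-v_j$. Then $\sum v_i\chi_{G_i}$ is the gradient of a convex function $\max_i(v_i\cdot x+b_i)$, and the exterior data force the $b_i$ to be equal. By lower semicontinuity and the bound on the total energy, the energy densities converge to $\mu_S$.

By monotonicity $\mu_S(\bar B_\rho(z))\le\Theta_S\rho^3$ for all $z$ and $\rho$. Hence, for $t$ small and fixed and $R$ large, the pair $(0,r_0)$ with $r_0=\tau R/20$ is $\delta$-good, and
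\[\Theta_u(z,R/20)\le\Theta_S+\tau/2,\qquad|z|\le R/2.\]
After increasing $r_*$, Theorem \ref{T2} gives \eqref{hyp} for all $|z|\le R/2$ and $r_*\le r\le r_0$.

4. Choose $R$ so that $r_0=2^Kr_*$ with $K$ an integer, and put $r_k=2^{-k}r_0$. Steps 1 and 2 give by induction $\delta$-good pairs $(z_k,r_k)$, $k\le K$, with $z_0=0$ and $|z_{k+1}-z_k|\le C\delta r_k$. Then $|z_K|\le R/2$, and all the pairs $(z_K,r_k)$ are $C\delta$-good. As $K\to\infty$, the maps $u(z_K+\cdot)$ subconverge to an entire minimizer $U$ for which $(0,2^jr_*)$ is $C\delta$-good for every $j\ge0$.

By Theorem \ref{T2} each blow-down $F$ of $U$ is a cone. It is therefore also a limit along a subsequence of the radii $2^jr_*$, and $\hat F$ is within $C\delta$ of a copy of $S$. If $\delta$ was chosen with $C\delta<\delta_2$, Lemma \ref{nopoly} shows that $F$ is not polyhedral.
\end{proof}

\end{document}
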